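\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\renewcommand{\thesection}{\Roman{section}}
\renewcommand{\thesubsection}{\Alph{subsection}}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\g}{\mathbf g}
\newcommand{\bg}{\bar{\mathbf g}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}

\title{The Geodesic Approximation for the Vacuum Einstein Equations:\\
Kaluza--Klein monopoles and ALE instantons in slow motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
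We prove Manton's geodesic approximation for the Einstein vacuum equations in
$4+1$ dimensions, for any number of Kaluza--Klein monopoles and for every
hyperk\"ahler ALE gravitational instanton. If the moduli start with speed $\ep$,
the spacetime exists for a time of order $1/\ep$, its slices stay within
$O(\ep^2)$ of the static family, and the moduli follow a straight line up to
$O(\ep)$. Neither symmetry nor large separation is assumed. This confirms
Ruback's 1986 prediction that slow Kaluza--Klein monopoles pass each other
without deflection. The linearized problem has no spectral gap, and a Hardy
inequality takes its place.
\end{abstract}

\section{Introduction}

This paper compares the Einstein vacuum equations near a family of static
solutions with a mechanical system that has finitely many degrees of freedom:
free motion on the parameter space of the family. Our main example is the
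explicit family of Kaluza--Klein monopoles \cite{sorkin,gp}.

Manton \cite{manton} proposed that solitons which exert no static force on each
other move, at low speed, along geodesics of the kinetic energy metric on their
moduli space. The proposal was soon applied to gravity \cite{ruback,gr,fe}. It
consists in restricting the action to the static family, and so it does not by
itself say anything about exact solutions.

Three questions arise. Does a spacetime whose moduli start with speed $\ep$
survive for the time $1/\ep$ that they need in order to move? If so, does it stay
near the static family, although gravitational waves of arbitrarily low frequency
are available to take up its energy? And is the motion along the family the
predicted one?

The metric of $N$ monopoles at distinct points $q_1,\dots,q_N\in\R^3$ is
$-dt^2+g_q$, where $g_q$ is the multi-Taub--NUT metric
\begin{equation}\label{gh}
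g_q=V\,|dx|^2+V^{-1}\eta^2,\qquad V=1+\sum_{a=1}^N\frac1{2|x-q_a|},\qquad
d\eta=-*dV .
\end{equation}
Here $\eta$ is a connection on a circle bundle with period $2\pi$, and $*$ is the
Hodge star of $\R^3$. With one point added over each $q_a$, this is a smooth,
complete, Ricci-flat four-manifold. Ruback \cite{ruback} found that the kinetic
metric is flat, and concluded that slow monopoles do not interact at any
separation. We want to deduce this from the Einstein equations.

In flat spacetime the geodesic approximation was proved by Stuart for vortices
and for Yang--Mills--Higgs monopoles \cite{stuart1,stuart2}, and by Speight for
wave maps on a torus \cite{speight}; see the review \cite{review}. Those equations
are semilinear. For gravity, the theorems of \cite{stuart3,yang,hintz} concern a
small body moving on a timelike geodesic of a given spacetime, which is a
different limit. The stability theorems of \cite{abwy,hsw} concern products of
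Minkowski space with a compact manifold, and these contain no solitons. A single
monopole \cite{bcg} and the Eguchi--Hanson space \cite{bs} have been evolved
numerically under symmetry assumptions. We know of no earlier proof of Manton's
approximation for solitons of the vacuum equations.

We obtain three results. The first is an adiabatic theorem for linearly stable
families of noncompact Ricci-flat manifolds (Theorem II.1). The second is that it
applies to all hyperk\"ahler ALE spaces, whose periods then move linearly in time
(Theorem III.1). The third is Ruback's prediction, for every $N$ and every
straight-line motion without collision (Theorem IV.1). As a consequence,
arbitrarily small perturbations of a nonflat ALE space, or of two or more
monopoles, can produce arbitrarily large curvature.

Two ideas in the proof come from earlier work. Modulating the parameters, and
using a Hardy-type norm when the continuous spectrum reaches zero, follow Stuart
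\cite{stuart2}, who credits the norm to Taubes. The slowly varying source is
removed by an integration by parts in time, for which an infrared integrability
condition suffices in place of a gap, as in the quantum adiabatic theorem of Avron
and Elgart \cite{ae}. What we add is a wave gauge whose reference metric is steered
by a delayed feedback from the solution. It needs only local information about
the zero modes. This matters because the zero modes of (\ref{gh}) decay too slowly
for the usual $L^2$ orthogonality conditions to make sense on the energy space.

The theorems concern bounded intervals of the slow time $\ep t$. They do not
describe an actual collision, or the limit $t\to\infty$ at fixed $\ep$. The
corresponding question for extremal black holes \cite{gr,fe} also remains open,
since our proof uses the absence of a horizon.

\section{The Adiabatic Theorem and a Moving Gauge}

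Here we list four conditions on a family of Ricci-flat metrics and show that they
imply the geodesic approximation. The later sections verify them. We make no
attempt to minimize the number of derivatives.

Let $Q\subset\R^m$ be open. Let $p:\cX\to Q$ be a submersion with connected
noncompact fibres $X_q$ of dimension $n\ge3$, carrying a smooth family of metrics
$g_q$. Fix lifts $Y_a$ of the coordinate fields $\partial/\partial q^a$. Their
flows map fibres to fibres, so their Lie derivatives $\cL_a$ act on tensors along
the fibres. Put
\[
\zeta_a=\cL_a g .
\]
Let $D_a$ be the tensor derivation that equals $Y_a$ on functions and
$\cL_a+\frac12\zeta_a$ on vectors. Then $D_ag=0$. The Levi-Civita connection and
the curvature of a fibre are denoted by $\nabla$ and $\Rm$.

All bounds on the family are meant to be locally uniform in $q$. Fix a smooth
weight $\rho\ge1$ such that $(p,\rho)$ is proper and $|\nabla\rho|+|Y_a\rho|\le C$.
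We write $u=\cO(\rho^{-\sigma})$ if $u$, and each of its iterated derivatives by
$\nabla$ and the $D_a$, is bounded by a multiple of $\rho^{-\sigma}$. On a fibre,
$\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$, and $\|\cdot\|_j$ to
$H^j$. Let $\dot H^1$ be the space of tensors with $\nabla u,\ u/\rho\in L^2$.
Cutting off with functions of $\rho/R$ shows that $C_c^\infty$ is dense in it. For
symmetric two-tensors put
\[
(Lh)_{ij}=\nabla^*\nabla h_{ij}-2R_{ikjl}h^{kl},\qquad
\cQ(h)=\int|\nabla h|^2-2R_{ikjl}h^{ij}h^{kl}.
\]
The family is called {\em admissible} if the following hold.
\begin{itemize}
\item[(A)] The fibres are complete and Ricci-flat, their injectivity radius is
bounded below, and $\Rm=\cO(\rho^{-3})$.
\item[(B)] Compactly supported functions satisfy
\begin{equation}\label{hardy}
\|u/\rho\|+\sup_x\|u\|_{L^2(B(x,1))}\le C\|\nabla u\| .
\end{equation}
\item[(C)] The $\zeta_a$ are linearly independent, trace-free and divergence-free.
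For some $\nu\ge2$ with $\rho^{-\nu}\in L^2$,
\[
\zeta_a=\cO(\rho^{-\nu}),\qquad [Y_a,Y_b]=\cO(\rho^{1-\nu}),\qquad
Z_{ab}:=D_a\zeta_b-\Gamma_{ab}^c\zeta_c=\cO(\rho^{-\nu-1}),
\]
where $\Gamma$ are the Christoffel symbols of the kinetic metric
$G_{ab}=\langle\zeta_a,\zeta_b\rangle$.
\item[(D)] $\cQ\ge0$ on $\dot H^1$, and its null space is spanned by the $\zeta_a$.
\end{itemize}
By Kato's inequality and density, (\ref{hardy}) holds for all tensors in
$\dot H^1$. Note that (D) gives $L\zeta_a=0$ and does not ask for a gap.

Given a path $q(t)$, the flow of $\dot q^aY_a$ identifies all the $X_{q(t)}$ with
$X=X_{q(0)}$. On $[0,t_1]\times X$ we get the Lorentzian metric
\begin{equation}\label{ref}
\bg=-dt^2+g_{q(t)},\qquad k:=\tfrac12\partial_tg_{q(t)}=\tfrac12\dot q^a\zeta_a .
\end{equation}
The volume form of the slices does not depend on $t$. We split spacetime tensors
into their time and space components, and measure them with $dt^2+g_{q(t)}$. The
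operators $\nabla$ and $D=\bar\nabla_{\partial_t}$ act on each component, and
$D=\dot q^aD_a$ on tensors that come from $\cX$. We extend $L$ to spacetime tensors
$h$ by letting it act as $\nabla^*\nabla$ on $h_{00}$ and $h_{0i}$, and extend
$\cQ$ accordingly. Then (D) remains true.

By {\em vacuum data} on $X_q$ we mean a solution $(\tilde g,\tilde k)$ of the
constraint equations such that $\tilde g-g_q\in\dot H^1$ and
$\nabla\tilde g,\tilde k\in H^j$ for all $j$. Throughout, $s=2\ell\ge n+4$ is a
fixed even integer.

\head{Theorem II.1}
Let $\gamma:[0,T]\to Q$ be a geodesic of the kinetic metric of an admissible
family. There are $c,C>0$ with the following property. Suppose that
$0<\ep^2\le\delta\le c\,\ep$, and that $(\tilde g,\tilde k)$ are vacuum data on
$X=X_{\gamma(0)}$ with
\begin{equation}\label{data}
\|\nabla(\tilde g-g_{\gamma(0)})\|_s
+\big\|\tilde k-\tfrac\ep2\,\gamma'(0)^a\zeta_a\big\|_s\le\delta .
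\end{equation}
Then there are a smooth path $q:[0,T/\ep]\to Q$ with $q(0)=\gamma(0)$, and a
Ricci-flat Lorentzian metric $\g=-dt^2+g_{q(t)}+h$ on $[0,T/\ep]\times X$ with
these data, such that for all $t\in[0,T/\ep]$
\begin{equation}\label{main1}
\|h\|_{L^\infty}+\|\nabla h\|_s+\|Dh\|_s+\|D^2h\|_{s-1}\le C\delta ,
\end{equation}
\begin{equation}\label{main2}
|q(t)-\gamma(\ep t)|\le C\delta/\ep,\qquad
|\dot q(t)-\ep\gamma'(\ep t)|\le C\delta .
\end{equation}

\medskip
Remarks: 1. Any $\delta=o(\ep)$ gives convergence to the geodesic. Data with
$\delta=O(\ep^2)$ always exist, by Corollary II.1.1.

2. By (\ref{main1}) the slices are Cauchy surfaces, so $\g$ is part of the maximal
globally hyperbolic development of the data.

3. The infrared condition that replaces the gap is $\rho Z_{ab}\in L^2$. By
(\ref{hardy}) it makes the leading source term a bounded functional on $\dot H^1$.

\medskip
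Proof: Fix a compact neighbourhood $Q_0\subset Q$ of $\gamma([0,T])$. Constants
depend only on the family, $\gamma$, $Q_0$ and $s$. In this proof $A*B$ denotes a
linear combination of contractions of $A\otimes B$. The variation formulas for
the connection and the curvature give
\begin{equation}\label{comm}
[D,\nabla]u=k*\nabla u+\nabla k*u,\qquad D\,\Rm=g*\nabla^2k+k*\Rm .
\end{equation}
Since $\nu\ge2$, it follows from (\ref{hardy}) that along any path in $Q_0$
\begin{equation}\label{qdot}
\Big|\frac d{dt}\cQ(u)-2\cQ(u,Du)\Big|\le C|\dot q|\,\|\nabla u\|^2,
\end{equation}
and likewise for the form $\|\nabla u\|^2$.

\step{Step 1: Two static facts.}
The first is
\begin{equation}\label{orth}
\langle Z_{ab},\zeta_c\rangle=0 .
\end{equation}
Indeed, projecting $D_a\zeta_b$ orthogonally on the span of the $\zeta_c$ defines a
connection on $Q$ that preserves $G$. Its torsion is the projection of
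$D_a\zeta_b-D_b\zeta_a=\cL_{[Y_a,Y_b]}g$. This tensor is orthogonal to the
divergence-free $\zeta_c$, because integration by parts with a cutoff at
$\rho\sim R$ leaves an error of at most $C\int_{\rho>R}\rho^{-2\nu}\to0$. So the
connection is that of Levi-Civita, which is (\ref{orth}).

Cut off the $\zeta_a$ at a large value of $\rho$ and take linear combinations. This
gives smooth tensors $\chi^a$, compactly supported in each fibre, with
$\langle\chi^a,\zeta_b\rangle=\delta^a_b$ over a neighbourhood of $Q_0$. Put
$b^a(h)=\langle h,\chi^a\rangle$, so that $|b(h)|\le C\|\nabla h\|$. The second fact
is
\begin{equation}\label{coer}
\|\nabla h\|^2\le C\big(\cQ(h)+|b(h)|^2\big),\qquad h\in\dot H^1,\quad q\in Q_0 .
\end{equation}
Suppose it fails on one fibre. Take $h_j$ with $\|\nabla h_j\|=1$ and
$\cQ(h_j)+|b(h_j)|^2\to0$, converging weakly to $h$. The curvature term of $\cQ$ is
weakly continuous, by Rellich's theorem, (\ref{hardy}) and $|\Rm|\le C\rho^{-3}$.
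Hence $2\int R_{ikjl}h^{ij}h^{kl}=1$, while $\cQ(h)\le0$ and $b(h)=0$. By (D) the
last two properties force $h=0$, which contradicts the first. For uniformity in
$q$, transport $h$ along a short segment by $Dh=0$. By (\ref{qdot}), each term of
(\ref{coer}) changes by at most $C|q-q'|\,\|\nabla h\|^2$. So the inequality holds
near each point with twice the constant, and $Q_0$ is compact.

\step{Step 2: The gauge and the path.}
For a given path write $\g=\bg+h$ and
\[
W_\mu=\g^{\alpha\beta}\big(\bar\nabla_\alpha h_{\beta\mu}
-\tfrac12\bar\nabla_\mu h_{\alpha\beta}\big).
\]
The reduced Einstein equation $2\Ric(\g)=\cL_W\g$ reads
\begin{equation}\label{red}
\g^{\alpha\beta}\bar\nabla_\alpha\bar\nabla_\beta h_{\mu\nu}
=\g^{\alpha\beta}\bg^{\lambda\sigma}
\big(\g_{\mu\lambda}\bar R_{\nu\alpha\sigma\beta}
+\g_{\nu\lambda}\bar R_{\mu\alpha\sigma\beta}\big)
+\g^{-1}*\g^{-1}*\bar\nabla h*\bar\nabla h .
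\end{equation}
At $t=0$ we set $h_{0\mu}=0$, $\g_{ij}=\tilde g_{ij}$ and
$\partial_t\g_{ij}=2\tilde k_{ij}$. The condition $W=0$ then determines $Dh_{0\mu}$
algebraically.

We use the standard local theory of this quasilinear wave system
\cite[Ch.~VI and App.~III]{cb}. There is a unique local solution with $h-h(0)$ and
$\partial_th$ continuous in every $H^j$. It continues as long as $\|h\|_{L^\infty}$
is small and $\|\nabla h\|_s+\|Dh\|_s$ is bounded. The constraints imply $W\equiv0$,
so $\Ric(\g)=0$. The theory is applied to the unknown $h-h(0)$. Its source lies in
every $H^j$ by (\ref{hardy}), since the terms that contain no derivative of $h$ have
coefficients of size $\rho^{-2}$, and the term independent of $h$ has size
$\rho^{-\nu}$.

Now we choose the path. Let $b(t)=b(h(t))$ for $t\ge0$ and $b(t)=b(0)$ for $t<0$.
Fix $0\le\kappa\in C_c^\infty((\frac18,\frac14))$ with integral one, and require
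\begin{equation}\label{mod}
\dot q=v+\beta,\qquad \dot v^c+\Gamma^c_{ab}\,\dot q^av^b=0,\qquad
\beta(t)=\int\kappa(t')\,b(t-t')\,dt',
\end{equation}
with $q(0)=\gamma(0)$ and $v(0)=\ep\gamma'(0)$. The vector $b(0)$ is fixed by the
data. Once $h$ is known up to time $t_0$, the smooth function $\beta$, and hence the
path, is known up to time $t_0+\frac18$. So the coupled problem is solved in
successive intervals by the local theory with a {\em given} reference metric.

Put
\[
\cM(t)=\delta+\sup_{[0,t]}\big(\|\nabla h\|_s+\|Dh\|_s\big).
\]
Since $|\beta(0)|=|b(0)|\le C\delta$, we have $\cM(0)\le C\delta$. From now on we
work on an interval, contained in $[0,T/\ep]$, on which
\begin{equation}\label{boot}
q(t)\in Q_0,\qquad \cM(t)\le\ep .
\end{equation}
There $\ep^2\le\cM\le\ep$. By (\ref{hardy}) and the local Sobolev inequality,
\begin{equation}\label{basic}
\|h\|_{L^\infty}+\|h/\rho\|+|\beta|+|\dot\beta|\le C\cM .
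\end{equation}
Since $v$ is parallel, $|v|\le C\ep$. Therefore $|\dot q|\le C\ep$,
$|\dot v|\le C\ep^2$ and $|\ddot q|\le C\ep$.

\step{Step 3: The equation for $h$.}
Write $e\prec w$ if $e$ and each of its spatial derivatives is bounded by a
constant times $w$. We have $k,Dk\prec\ep\rho^{-\nu}$. The Gauss, Codazzi and Ricci
equations give $\overline{\Rm}-\Rm\prec\ep\rho^{-\nu}$. Because the slices are
Ricci-flat and $k$ is trace-free and divergence-free, they also give
\[
\Ric(\bg)=Dk-|k|^2dt^2 .
\]
Let $H=\g^{-1}-\bg^{-1}$ and
\[
\cB=H^{00}D^2+2H^{0i}\nabla_iD+H^{ij}\nabla_i\nabla_j .
\]
Using $\bar\nabla_i=\nabla_i+k*$ and (\ref{comm}), Eq.~(\ref{red}) becomes
\begin{equation}\label{heq}
D^2h+Lh-\cB h=-2Dk+2|k|^2dt^2+F .
\end{equation}
Here $F$ is a sum of terms of the types
\[
\partial h*\partial h,\qquad \Rm*h*h,\qquad e*\partial h,\qquad e*h,
\]
with coefficients that are smooth functions of $h$. The symbol $\partial$ stands for
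$D$ or $\nabla$, and $e\prec\ep\rho^{-\nu}$. Since $H^s$ is an algebra,
(\ref{basic}) gives $\|F\|_s\le C\ep\cM$. In the same way
$\|H\|_{L^\infty}+\|\partial H\|_s\le C\cM$.

By (\ref{mod}), $2Dk=D(\beta^a\zeta_a)+\dot q^av^bZ_{ab}$. Define
\[
u_0=h,\qquad \Pi_0=Dh+\beta^a\zeta_a,\qquad
S_0=v^av^bZ_{ab}-\tfrac12|v^a\zeta_a|^2dt^2,
\]
\[
u_1=L^\ell h,\qquad \Pi_1=Du_1,\qquad S_1=L^\ell S_0 .
\]
We claim that for $j=0,1$
\begin{equation}\label{sys}
D\Pi_j+Lu_j=\cB u_j-S_j+F_j,\qquad \|F_j\|\le C\ep\cM .
\end{equation}
For $j=0$ this is (\ref{heq}), and the bound holds even in $H^s$, since replacing
$\dot q$ by $v$ costs $C\ep|\beta|$. Solving the equation for $D^2h$ gives
\begin{equation}\label{d2}
\|D^2h\|_{s-1}\le C\cM .
\end{equation}
For $j=1$ apply $L^\ell$ to the equation with $j=0$. Besides $L^\ell F_0$, three
errors appear.

(i) $L^\ell D(\beta^a\zeta_a)=\beta^aL^\ell D\zeta_a$, because $L\zeta_a=0$. Its norm
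is at most $C\ep\cM$.

(ii) $[D^2,L^\ell]h=2[D,L^\ell]Dh+[D,[D,L^\ell]]h$. By (\ref{comm}) both commutators
on the right are spatial operators of order at most $s$ with coefficients
$\prec\ep\rho^{-\nu}$. The norm is at most $C\ep\cM$.

(iii) $[L^\ell,\cB]h$. It contains terms $\nabla^iH*\nabla^{i'}\partial^2h$, with
bounded coefficients, $i\ge1$ and $i+i'\le s$. These are bounded by
$C\|\nabla H\|_{s-1}\|\partial^2h\|_{s-1}$. In the remaining terms $H$ multiplies a
spatial operator of order at most $s+1$ applied to $h$, or of order at most $s$
applied to $Dh$, with coefficients $\prec\rho^{-2}$. By (\ref{d2}) the total is at
most $C\cM^2\le C\ep\cM$.

This proves (\ref{sys}). We also have $\|\Pi_j\|+\|Du_j\|+\|\nabla u_j\|\le C\cM$.
Finally, (C) gives $S_j\prec\ep^2\rho^{-\nu-1}$ and $DS_j\prec\ep^3\rho^{-\nu-1}$.
Together with (\ref{orth}) this yields
\begin{equation}\label{source}
\|\rho S_j\|\le C\ep^2,\qquad \|\rho\,DS_j\|\le C\ep^3,\qquad
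\langle S_0,\zeta_a\rangle=0 .
\end{equation}

\step{Step 4: Energy.}
Let $E_j=\|\Pi_j\|^2+\cQ(u_j)$. Since $\langle\zeta_a,Lh\rangle=0$, we have
$\cQ(u_j,Du_j)=\langle\Pi_j,Lu_j\rangle$ for both values of $j$. By (\ref{qdot}) and
(\ref{sys}),
\[
\dot E_j=2\langle\Pi_j,\cB u_j-S_j\rangle+O(\ep\cM^2)
=2\langle Du_j,\cB u_j-S_j\rangle+O(\ep\cM^2).
\]
The second equality uses $\langle\zeta_a,S_0\rangle=0$ and $\|\cB h\|\le C\cM^2$. This
is the place where the geodesic equation matters.

Integration by parts in space, with $|H|+|\partial H|\le C\cM$, gives
\[
2\langle Du_j,\cB u_j\rangle
=\frac d{dt}\int\big(H^{00}|Du_j|^2-H^{ik}\,\nabla_iu_j\cdot\nabla_ku_j\big)
+O(\cM^3),
\]
and the integral is itself $O(\cM^3)$. The term with $S_j$ is too large to be
estimated directly over a time $1/\ep$. We write it as
\[
\langle Du_j,S_j\rangle=\frac d{dt}\langle u_j,S_j\rangle-\langle u_j,DS_j\rangle .
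\]
By (\ref{hardy}) and (\ref{source}),
\[
|\langle u_j,S_j\rangle|\le C\ep^2\cM,\qquad
|\langle u_j,DS_j\rangle|\le C\ep^3\cM\le C\ep\cM^2 .
\]
Integrating, we find for $E(t)=\sup_{[0,t]}(E_0+E_1)$
\begin{equation}\label{energy}
E(t)\le C\Big(\delta^2+\ep^2\cM(t)+\ep\cM(t)^2+\ep\int_0^t\cM^2\Big).
\end{equation}

\step{Step 5: The zero modes.}
Differentiating $b^a=\langle h,\chi^a\rangle$ gives
\[
\dot b=-\beta+f,\qquad f^a=\langle\Pi_0,\chi^a\rangle+\langle h,D\chi^a\rangle .
\]
Let $b_*$ and $f_*$ be the suprema of $|b|$ and $|f|$ on $[0,t]$. Then
$|\dot b|\le b_*+f_*$, and so $|b-\beta|\le\frac14(b_*+f_*)$. From
$\dot b+b=(b-\beta)+f$ we get $b_*\le|b(0)|+\frac14b_*+\frac54f_*$. Hence
\[
b_*\le C\big(\delta+E^{1/2}+\ep\cM\big).
\]
By (\ref{coer}), and since $Dh=\Pi_0-\beta^a\zeta_a$, the same bound holds for
$\|\nabla h\|+\|Dh\|$.

For the higher derivatives, elliptic estimates in bounded geometry, (\ref{comm})
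and (\ref{hardy}) give
\[
\|Dh\|_s\le C\big(\|\Pi_1\|+\|Dh\|+\ep\cM\big),\qquad
\|\nabla h\|_s\le C\big(\|\nabla u_1\|+\|\nabla h\|_{s-1}\big).
\]
Moreover $\|\nabla u_1\|^2\le\cQ(u_1)+C\|\nabla h\|_{s-1}^2$. Interpolation removes
$\|\nabla h\|_{s-1}$, and we arrive at
\begin{equation}\label{control}
\cM^2\le C\big(\delta^2+E+\ep^2\cM^2\big).
\end{equation}

\step{Step 6: Conclusion.}
Recall that $\ep^2\le\delta$ and $\ep\le c$. For small $c$, (\ref{energy}) and
(\ref{control}) give $\cM(t)^2\le C\delta^2+C\ep\int_0^t\cM^2$. By Gronwall's
inequality $\cM\le C\delta$, since $t\le T/\ep$.

In the slow time $\ep t$, the pair $(q,v/\ep)$ solves the first-order form of the
geodesic equation with an error of at most $C|\beta|/\ep\le C\delta/\ep$. It has the
same initial value as $(\gamma,\gamma')$. Gronwall's inequality now gives
(\ref{main2}). For small $c$ these bounds place $q(t)$ in the interior of $Q_0$ and
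make $\cM\le\ep/2$. So (\ref{boot}) persists, and the solution continues up to time
$T/\ep$. Eq.~(\ref{main1}) follows from (\ref{basic}) and (\ref{d2}).
\hfill$\Box$

\medskip
The constraints can always be solved within the accuracy that the theorem asks for.

\head{Corollary II.1.1}
For every geodesic $\gamma:[0,T]\to Q$ of an admissible family and all small $\ep$,
there are vacuum data satisfying (\ref{data}) with $\delta=C\ep^2$. For their
development, $h=O(\ep^2)$ and $q(t)=\gamma(\ep t)+O(\ep)$ on $[0,T/\ep]$.

\medskip
Proof: Let $g=g_{\gamma(0)}$ and $k_0=\frac\ep2\gamma'(0)^a\zeta_a$. The tensor $k_0$
is trace-free and divergence-free. By the conformal method \cite[Ch.~VII]{cb}, the
pair $\tilde g=(1+u)^{4/(n-2)}g$, $\tilde k=(1+u)^{-2}k_0$ solves the constraints if
\[
\nabla^*\nabla u=\frac{n-2}{4(n-1)}\,|k_0|^2\,(1+u)^{-(3n-2)/(n-2)} .
\]
By (\ref{hardy}), the Riesz theorem and elliptic regularity, $\nabla^*\nabla u=f$ has
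a unique solution in $\dot H^1$, with
\[
\|u\|_{L^\infty}+\|\nabla u\|_s\le C\big(\|\rho f\|+\|f\|_{s-1}\big).
\]
Since $|k_0|^2\prec\ep^2\rho^{-2\nu}$, the resulting fixed point map is a contraction
of the ball $\|\nabla u\|_s\le C\ep^2$. Elliptic regularity puts $\nabla u$ in every
$H^j$. \hfill$\Box$

\section{An Adiabatic Theorem for ALE Instantons}

We treat the ALE spaces first. Their zero modes decay quickly, and the necessary
estimates follow from scaling. The quotient construction recalled here will serve
again for the monopoles.

\subsection{Hyperk\"ahler Quotients}

Let $M$ be hyperk\"ahler, with complex structures $I_i$ and forms
$\omega_i=g(I_i\cdot,\cdot)$, $i=1,2,3$. Let a compact group $\cG$ preserve this
structure, with generators $K_\xi$ and an equivariant moment map $\mu$, so that
$d\mu_i^\xi=\iota_{K_\xi}\omega_i$. Let $\mathfrak z$ be the space of invariant
elements of the dual Lie algebra, with a basis $z_a$. Where the action is free, the
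quotients
\[
X_q=\mu^{-1}(q)/\cG,\qquad q\in\R^3\otimes\mathfrak z,
\]
are hyperk\"ahler and are the fibres of a submersion \cite{hklr}. We assume that they
have dimension four. The moduli now carry a double index $ai$.

The next lemma combines known facts \cite{hp,gn}. Its proof is in the Appendix.

\head{Lemma III.1}
The coordinate fields have unique lifts $Y_{ai}$ which at each point of $M$ are of the
form $I_iK_\xi$. There are closed anti-self-dual forms $\theta_a$ on the fibres such
that
\begin{equation}\label{hk}
\cL_{ai}\,\omega_j=\delta_{ij}\theta_a,\qquad
\zeta_{ai}=\theta_a(\cdot,I_i\cdot),\qquad
\zeta_{ai}\cdot\zeta_{bj}=\delta_{ij}\,\theta_a\cdot\theta_b ,
\end{equation}
where the dot is the pointwise product of tensors. The $\zeta_{ai}$ are trace-free and
divergence-free. If (A) and (B) hold, and the $\theta_a$ are a basis of the closed
anti-self-dual forms in $\dot H^1$, then the $\zeta_{ai}$ are independent and (D) holds.

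\subsection{Kronheimer's Family}

We use the following results of Kronheimer \cite{kron}. To each nontrivial finite
group $\Lambda\subset SU(2)$ he associates a quaternionic vector space $M$, a linear
action of a compact group $\cG$, and a quadratic moment map. Let $Q$ be the complement
in $\R^3\otimes\mathfrak z$ of the root walls, which are finitely many subspaces of
codimension three. Then:
\begin{itemize}
\item For $q\in Q$ the action on $\mu^{-1}(q)$ is free, and $X_q$ is a connected,
complete, nonflat ALE space asymptotic to $\R^4/\Lambda$.
\item The action on $\mu^{-1}(0)\setminus\{0\}$ is free, and the quotient is the flat
cone $(\R^4\setminus\{0\})/\Lambda$.
\item The periods are $[\omega_i]=\sigma(q_i)$, where
$\sigma:\mathfrak z\to H^2(X_q;\R)$ is a linear isomorphism, locally constant in $q$.
\item Every nonflat hyperk\"ahler ALE four-manifold is one of the $X_q$.
\end{itemize}

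\head{Theorem III.1}
Kronheimer's family is admissible, and its kinetic metric is constant in the
coordinates $q$. Hence Theorem II.1 and Corollary II.1.1 hold for every segment
$\gamma(\tau)=q^0+\tau w$, $0\le\tau\le T$, that lies in $Q$.

\medskip
Remark: For the Eguchi--Hanson space $Q=\R^3\setminus\{0\}$, and the area of the
minimal sphere is proportional to $|q|$. On a radial segment the area therefore
changes linearly in time, up to $O(\delta/\ep)$. This is the law derived formally in
\cite{bs}.

\medskip
Proof: Take $\rho=(1+|y|^2)^{1/2}$, $y\in M$. The objects in Lemma III.1 are smooth
wherever the action is free, which includes the cone over $q=0$. The dilation
$y\mapsto\lambda y$ multiplies both $q$ and the metric by $\lambda^2$. So the pointwise
norms of $Y$, $\Rm$, $\zeta$ and $[Y,Y']$ are homogeneous of degrees $-1,-2,-2$ and
$-3$. Each $\nabla$ lowers the degree by one, and each $D_{ai}$ by two.

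If $\mu(y)$ is bounded and $|y|$ is large, then $\mu(y/|y|)=O(|y|^{-2})$, and $y/|y|$
lies in a fixed compact set on which the action is free. A tensor of degree $-d$ is
therefore bounded by $C\rho^{-d}$. If it vanishes on the cone, it is bounded by
$C\rho^{-d-2}$.

The curvature vanishes on the cone. So does $\theta_a$: on $\R^4\setminus\{0\}$ its
components are harmonic and homogeneous of degree $-2$, so it is $|x|^{-2}$ times a
constant form, and such a form is closed only if it is zero. Thus
\begin{equation}\label{aledecay}
\Rm,\ \zeta_{ai},\ D_{bj}\zeta_{ai}=\cO(\rho^{-4}),\qquad
[Y_{ai},Y_{bj}]=\cO(\rho^{-3}).
\end{equation}
The bound on the injectivity radius follows from the ALE asymptotics. Condition (B)
follows from the Euclidean Hardy and Sobolev inequalities on the end, together with
the Poincar\'e inequality on a compact connected piece. The constants are locally
uniform, because the flows of the $Y_{ai}$ are quasi-isometries with bounded
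derivatives.

By (\ref{hk}), $[\theta_a]=\sigma(z_a)$. These classes are a locally constant basis of
$H^2\cong H^2_c$. By (\ref{aledecay}), $\theta_a$ has a primitive of size $\rho^{-3}$ on
the end. It can therefore be replaced by a compactly supported form in the same class
without changing $\langle\theta_a,\theta_b\rangle=-2\int\theta_a\wedge\theta_b$. This
number is thus topological. So $G$ is constant, $\Gamma=0$, and (C) holds with $\nu=3$.

It remains to show that a closed anti-self-dual form $\theta\in\dot H^1$ is a
combination of the $\theta_a$. By (\ref{hardy}), density and elliptic regularity,
$\theta$ tends to zero at infinity. Such forms satisfy the refined Kato inequality
$|\nabla\theta|^2\ge\frac32\big|\nabla|\theta|\big|^2$ \cite{seaman}. With the
Weitzenb\"ock formula, it shows that $u=|\theta|^{1/2}$ obeys
\[
\Delta u\ge-C_0r^{-4}u
\]
on the end, wherever $u>0$. Here $r$ is the radius in ALE coordinates and
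$\Delta=-\nabla^*\nabla$.

We have $\Delta r^{-d}=-(d(2-d)+o(1))\,r^{-d-2}$. So for large $R$ and all
$A,\alpha>0$, the function $\phi=Ar^{-3/2}+\alpha(1+r^{-1})$ satisfies
$\Delta\phi<-C_0r^{-4}\phi$ on $r\ge R$. It follows that $u/\phi$ has no positive
interior maximum there. Choose $A$ so that $u\le Ar^{-3/2}$ at $r=R$. Since
$u/\phi\to0$ at infinity, $u\le\phi$. Letting $\alpha\to0$ gives $|\theta|\le A^2r^{-3}$,
so $\theta\in L^2$.

On an ALE four-manifold the space of $L^2$ harmonic two-forms is isomorphic to the
image of $H^2_c$ in $H^2$ \cite[Theorem 1A]{hhm}. Its dimension is $\dim\mathfrak z$,
so the $\theta_a$ span it. Lemma III.1 gives (D). \hfill$\Box$

\section{Adiabatic Theorem for Kaluza--Klein Monopoles}

The metrics (\ref{gh}) have only three large dimensions at infinity, and their zero
modes decay like $|x|^{-2}$. Thus $\rho\,\zeta$ is not square integrable. We shall see
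that $\rho Z$ is, which is all that Theorem II.1 requires.

\subsection{The Model}

Let $Q\subset\R^{3N}$ be the set of configurations of distinct points. A metric of the
form $V|dx|^2+V^{-1}\eta^2$ with $d\eta=-*dV$ has the K\"ahler forms
$\omega_i=\eta\wedge dx_i+V*dx_i$. The generator $K$ of the circle satisfies
$\iota_K\omega_i=dx_i$.

Following \cite{grg}, take $M=(\R^3\times S^1)\times\mathbb H^N$. Each factor has a
metric of this form, with base point $y_a\in\R^3$, connection $\eta_a$, generator $K_a$
and potential
\[
V_0=1,\qquad V_a=\frac1{2|y_a|}\quad(1\le a\le N).
\]
Let $\cG$ be the torus generated by the $K_0-K_a$. Its moment maps are $q_a=y_0-y_a$.
Over $Q$ at most one of $y_1,\dots,y_N$ vanishes, so the action is free. Restricting
the K\"ahler forms to a level set shows that $X_q$ is (\ref{gh}), with $x=y_0$,
$V=\sum_0^NV_a$ and $\eta=\sum_0^N\eta_a$. This manifold is simply connected. We take
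$\rho=\langle x\rangle=(1+|x|^2)^{1/2}$.

The vectors $I_iK_\xi$ are those which are annihilated by every $\eta_b$ and which move
$y_b$ with velocity $c_be_i$, where $\sum_0^NV_bc_b=0$. For $Y_{ai}$ we need
$c_0-c_b=\delta_{ab}$. Hence
\begin{equation}\label{lift}
\eta(Y_{ai})=0,\qquad Y_{ai}\,x=f_a\,e_i,\qquad f_a=V_a/V .
\end{equation}
Contracting the first equation of (\ref{hk}) with $K$ gives $\iota_K\theta_a=df_a$. An
anti-self-dual form is determined by its contraction with one nonzero vector, so
\begin{equation}\label{theta}
\theta_a=\eta\wedge df_a-V*df_a .
\end{equation}

\subsection{Decay and Spectral Properties}

\paragraph{Decay.}
Let $\mathcal S^{-d}$ be the class of circle-invariant tensors whose components in the
coframe $(dx_i,\eta)$ satisfy $|\partial_{x,q}^\alpha u|\le C_\alpha|x|^{-d-|\alpha|}$
for large $x$. The functions $V-1$ and $f_a$ lie in $\mathcal S^{-1}$. The form $d\eta$
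on the total space is the sum of the pullbacks of $-*dV_a$ by $y_a=x-q_a$, and has
coefficients in $\mathcal S^{-2}$.

So the connection coefficients of the coframe lie in $\mathcal S^{-2}$. By (\ref{lift}),
so do $\cL_{ai}\,dx_j=\delta_{ij}df_a$ and $\cL_{ai}\,\eta=\iota_{Y_{ai}}d\eta$.
Consequently $\nabla$ and $D_{ai}$ map $\mathcal S^{-d}$ to $\mathcal S^{-d-1}$, and
\begin{equation}\label{alfdecay}
\zeta_{ai},\ [Y_{ai},Y_{bj}],\ \nabla K\in\mathcal S^{-2},\qquad
\Rm,\ D_{bj}\zeta_{ai}\in\mathcal S^{-3}.
\end{equation}
The length of the circles tends to $2\pi$, so the injectivity radius is bounded below.
This proves (A). The volume element is $2\pi V\,d^3x$, so $\rho^{-2}\in L^2$.

\paragraph{The Hardy inequality.}
On functions of $x$ the Laplacian is $V^{-1}\Delta_{\R^3}$. For any $x_0\in\R^3$, the
function $\phi=\langle x-x_0\rangle^{-1/2}$ is smooth and positive on $X_q$, and
$-\Delta_{\R^3}\phi\ge\frac14\langle x-x_0\rangle^{-2}\phi$. Expanding
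$\int\phi^2|\nabla(u/\phi)|^2\ge0$ gives
\[
\int V^{-1}\langle x-x_0\rangle^{-2}u^2\le4\|\nabla u\|^2 .
\]
Since $x_0$ is arbitrary, this bounds both terms of (\ref{hardy}) outside small balls
around the $N$ points where $V^{-1}=0$. The Poincar\'e inequality takes care of these
balls. This proves (B).

\paragraph{Zero modes.}
Let $\theta\in\dot H^1$ be closed and anti-self-dual. We show first, by an argument of
Hitchin \cite{hitchin}, that it is circle-invariant. Since $|K|\le1$ and
$|\nabla K|\le C\rho^{-2}$, the form $\cL_K\theta$ lies in $L^2$. So does every Fourier
component $\theta^{(j)}$ with $j\ne0$. Such a component is coclosed, and it has the
$L^2$ primitive $\iota_K\theta^{(j)}/(\sqrt{-1}\,j)$. On a complete manifold it must
vanish.

Now $\iota_K\theta$ is closed. Hence $\iota_K\theta=df$ for a smooth invariant function
$f$, and $\theta=\eta\wedge df-V*df$. The equation $d\theta=0$ says that $Vf$ is harmonic
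on $\R^3$ away from the $q_a$. Since $f$ is locally bounded,
$Vf=\sum_1^Nc_aV_a+\psi$ with $\psi$ harmonic on all of $\R^3$.

The condition $\theta/\rho\in L^2$ gives
$\int\langle x\rangle^{-2}|\partial_xf|^2\,d^3x<\infty$. By Hardy's inequality along
rays, $\int_{|x|>R}|x|^{-4}f^2\,d^3x<\infty$ for large $R$, and the same follows for
$\psi$. Expansion in spherical harmonics shows that $\psi$ is constant. Since
$1/V=1-\sum_1^Nf_a$, the form $\theta$ is a combination of the $\theta_a$.

\subsection{The Kinetic Metric}

Because $V$, $Vf_a$ and $Vf_b$ are harmonic,
\[
\Delta_{\R^3}(V_aV_b/V)=2V\,\partial_xf_a\cdot\partial_xf_b
\]
away from the centres. The function $V_aV_b/V$ has no flux at infinity. Near $q_c$ it
is $\delta_{ac}\delta_{bc}V_c$ plus a Lipschitz function. By (\ref{theta}) and the
divergence theorem,
\[
\langle\theta_a,\theta_b\rangle
=8\pi\int V\,\partial_xf_a\cdot\partial_xf_b\,d^3x=8\pi^2\delta_{ab}.
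\]
So the $\theta_a$ are independent, and we recover Ruback's flat metric \cite{ruback}:
\begin{equation}\label{flat}
G=8\pi^2\sum_a|dq_a|^2 .
\end{equation}

\subsection{The Adiabatic Theorem}

\head{Theorem IV.1}
Let $q_a^0,w_a\in\R^3$, $1\le a\le N$, be such that the points $q_a^0+\tau w_a$ are
distinct for each $\tau\in[0,T]$. There are $c,C>0$ with the following property. Let
$0<\ep^2\le\delta\le c\,\ep$, and let $(\tilde g,\tilde k)$ be any vacuum data on
$X_{q^0}$ with
\[
\|\nabla(\tilde g-g_{q^0})\|_s
+\Big\|\tilde k-\frac\ep2\sum_{a,i}w_a^i\,\theta_a(\cdot,I_i\cdot)\Big\|_s\le\delta .
\]
Then their development contains a region $[0,T/\ep]\times X_{q^0}$ on which
$\g=-dt^2+g_{q(t)}+h$, where $h$ satisfies (\ref{main1}) and
\[
|q_a(t)-q_a^0-\ep t\,w_a|\le C\delta/\ep,\qquad |\dot q_a(t)-\ep w_a|\le C\delta .
\]
For all small $\ep$, such data exist with $\delta=O(\ep^2)$.

\medskip
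Remarks: 1. The monopoles may pass at any fixed nonzero distance, including distances
much smaller than their cores. The data need not be circle-invariant. For
$\delta=O(\ep^2)$, each moving monopole is deflected by an angle $O(\ep)$ at most.

2. The separations have a geometric meaning. If the segment from $q_a$ to $q_b$ meets no
other centre, the circles over it form a smooth sphere of area $2\pi|q_a-q_b|$. It is
calibrated by the K\"ahler form in the direction of the segment. By (\ref{main1}), the
infimum of the area in its homology class, in a slice of $\g$, is
$2\pi|q_a(t)-q_b(t)|\,(1+O(\delta))$.

\medskip
Proof: Conditions (A) and (B) were checked above. We also showed that the $\theta_a$ are
a basis of the closed anti-self-dual forms in $\dot H^1$, so Lemma III.1 gives (D). By
(\ref{flat}), $\Gamma=0$. Then Lemma III.1 and (\ref{alfdecay}) give (C) with $\nu=2$.
The geodesics are straight lines, and Theorem II.1 and Corollary II.1.1 apply.
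\hfill$\Box$

\medskip
A straight line can come arbitrarily close to the boundary of $Q$. This turns the
adiabatic theorem into a statement of instability.

\head{Corollary IV.1.1}
Let $(X,g)$ be a multi-Taub--NUT space with $N\ge2$, or a nonflat hyperk\"ahler ALE
four-manifold. For all $A,\alpha>0$ there are vacuum data with
$\|\nabla(\tilde g-g)\|_s+\|\tilde k\|_s<\alpha$ whose development has Kretschmann
scalar greater than $A$ at some point.

\medskip
Proof: We first find a segment in $Q$ that starts at the given metric and at whose end
$\sup|\Rm|^2>2A$. In the ALE case, move radially towards $q=0$. The space
$X_{\lambda q}$ is $X_q$ with its metric multiplied by $\lambda$, so the curvature grows
like $1/\lambda$.

In the monopole case, take a closest pair of centres and move one towards the other
until their distance is $d$. The sphere of Remark 2 is minimal and has area $2\pi d$. By
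the Gauss equation and the Gauss--Bonnet theorem, some sectional curvature is at least
$2/d$.

Now apply Corollary II.1.1 to this segment. The data are within $O(\ep)$ of $(g,0)$. By
(\ref{main1}) and Step 3 of the proof of Theorem II.1, the Kretschmann scalar of $\g$ is
$|\Rm(g_{q(t)})|^2+O(\ep)$. Take $t=T/\ep$ and $\ep$ small. \hfill$\Box$

\appendix
\section{Zero Modes of a Hyperk\"ahler Quotient}

We prove Lemma III.1. At a point of $\mu^{-1}(q)$, define $\xi$ by
$g(K_\xi,K_{\xi'})=z_a(\xi')$ for all $\xi'$. This has a unique solution because the
action is free. Put $Y=I_iK_\xi$. Then
\[
d\mu_j^{\xi'}(Y)=g(I_jK_{\xi'},I_iK_\xi).
\]
For $j=i$ this is $z_a(\xi')$. For $j\ne i$ it is $\pm d\mu_l^{\xi'}(K_\xi)$, with $l$ the
third index, and this vanishes because $q$ is invariant. So $Y$ is the required lift. It
is $\cG$-invariant and descends to the quotient.

Next, $\iota_Y\omega_j=g(I_jI_iK_\xi,\cdot)$. For $j\ne i$ this one-form vanishes on the
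tangent spaces of $\mu^{-1}(q)$. For $j=i$ it equals $-g(K_\xi,\cdot)$, which does not
depend on $i$. Cartan's formula gives $\cL_{ai}\,\omega_j=\delta_{ij}\theta_a$, with
$\theta_a$ closed and independent of $i$. Applying $\cL_{ai}$ to
$\omega_i\wedge\omega_j=0$, $j\neq i$, shows that $\theta_a\wedge\omega_j=0$ for every $j$.
So $\theta_a$ is anti-self-dual, and hence also coclosed.

Write $\theta_a=g(\Theta\cdot,\cdot)$. The skew endomorphism $\Theta$ commutes with the
$I_j$. Therefore $P=-\frac12I_i\Theta$ is symmetric and trace-free, and
\[
I_jP+PI_j=\delta_{ij}\Theta .
\]
This says that the variation of the three forms $\omega_j$ is the one produced by the
infinitesimal linear map $P$. The three forms determine the metric, equivariantly under
linear maps. Hence $\zeta_{ai}=2g(P\cdot,\cdot)=\theta_a(\cdot,I_i\cdot)$. This tensor is
divergence-free, because $\theta_a$ is coclosed and $I_i$ is parallel.

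The map $(\vartheta_1,\vartheta_2,\vartheta_3)\mapsto\sum_i\vartheta_i(\cdot,I_i\cdot)$ is
a parallel isometry from triples of anti-self-dual forms onto trace-free symmetric
tensors. This gives the last identity in (\ref{hk}). On a Ricci-flat manifold $L$ is the
Lichnerowicz Laplacian, which commutes with contraction by parallel tensors and equals
the Hodge Laplacian on forms. So for
$h=\frac14(\mathrm{tr}\,h)\,g+\sum_i\vartheta_i(\cdot,I_i\cdot)$ of compact support,
\[
\cQ(h)=\tfrac14\|\nabla\,\mathrm{tr}\,h\|^2+c_0\sum_i\|d\vartheta_i\|^2 ,
\]
where $c_0>0$ is a numerical constant. Under (A) and (B) the identity extends to
$\dot H^1$ by density. Thus $\cQ\ge0$. By (\ref{hardy}), $\cQ(h)=0$ exactly when $h$ is
trace-free and each $\vartheta_i$ is closed. If the $\theta_a$ are a basis of such forms,
the $\zeta_{ai}$ are a basis of the null space. \hfill$\Box$

\end{document}
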